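# The Donoho–Tanner phase transition holds for every incoherent tight frame

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a real or complex $M\times N$ unit norm tight frame, with $M/N\to\delta\in(0,1)$ and worst-case coherence at most $c/\log N$. We prove that basis pursuit with $F$, applied to a signal with random support and signs, has the same exact-recovery threshold as with a Gaussian matrix. This proves the universality observed experimentally for spikes and sines, equiangular tight frames, chirps, and partial Fourier and Hadamard matrices. The coherence condition is optimal up to a constant. We also prove recovery of all signals on a random support of linear size.

## 1. Introduction

### 1.1 The problem and previous results

Basis pursuit estimates a sparse vector $x$ by solving
$$\text{minimize }\|z\|_1\quad\text{subject to}\quad Az=Ax.\tag{BP}$$
For Gaussian $A$, exact recovery has a sharp threshold, the Donoho–Tanner curve [2, 3]. Donoho and Tanner [4] observed the same curve experimentally for partial Fourier and Hadamard matrices. Monajemi et al. [5] observed it for many deterministic frames. The best previous results toward a proof are the following.

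* **Independent entries or rows.** Universality of the threshold is known for broad classes of such matrices [6, 7, 8]. These classes do not include the structured examples.
* **Deterministic frames.** For tight frames of coherence at most $c/\log N$, signals with random support and signs are recovered up to sparsity $cM/\log N$ [9, 10, 11]. For spikes and sines, Candès and Romberg [9, §7] asked whether the logarithm is needed and whether the random signs are needed.
* **Random rows of a unitary matrix.** If the entries are at most $B/\sqrt N$, Chen et al. [12] recently proved recovery of all signals on a random support of size $cM/(B^2\log(eB^2/\delta))$. Their proof uses the randomness of the rows and does not locate the threshold.
* **Iterative algorithms.** Universality is known for a bounded number of iterations on matrices with off-diagonal entries of size $N^{-1/2+o(1)}$ [13, 14, 15, 16]. Dudeja, Sen and Lu [15] deduce universality for strongly convex regression with randomly signed incoherent frames. These results control averages over coordinates. Exact recovery by (BP) requires a dual certificate that is valid at every coordinate.

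### 1.2 Results

Fix $d\ge1$. A vector $x\in(\mathbb R^d)^N$ has blocks $x_i$ with Euclidean norms $|x_i|$. Put
$$\|x\|_1=\sum_i|x_i|,\qquad \|x\|_2^2=\sum_i|x_i|^2,\qquad \|x\|_\infty=\max_i|x_i|.$$
Real and complex basis pursuit are the cases $d=1$ and $d=2$.

For a linear map $A$ on $(\mathbb R^d)^N$, let $P$ be the orthogonal projection onto $V=(\ker A)^\perp$. Write $P_{ij}$ for its $d\times d$ blocks, and set $\mu=\max_{i\ne j}\|P_{ij}\|$. For $\delta\in(0,1)$, a sequence of such maps or subspaces, with $N\to\infty$, is **$\delta$-flat** if
$$\mu\to0\qquad\text{and}\qquad\max_i\|P_{ii}-\delta I\|\to0.$$
For a unit norm tight frame $F$ with worst-case coherence $\mu_F$, we have $P=\frac MNF^*F$. Hence $P_{ii}=\frac MNI$ and $\mu=\frac MN\mu_F$.

With $\gamma$ standard Gaussian in $\mathbb R^d$ and $0<b\le1$, define
$$\psi(p,b)=\frac1d\inf_{\tau\ge0}\Big\{p(d+\tau^2)+(1-p)\,\mathbb E(|\gamma|-b\tau)_+^2\Big\},\qquad\psi(p)=\psi(p,1).$$
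This function is concave in $p$, hence continuous on $(0,1)$. The curve $\delta=\psi(p)$ is the Donoho–Tanner curve for $d=1$ [3], and its complex counterpart for $d=2$ [17].

In both theorems, $A$ runs through a $\delta$-flat sequence, and $S$ is a uniformly random $k$-subset of $[N]$ with $k/N\to p\in(0,1)$. The constant $c>0$ depends only on $d,\delta,p$, and $N$ is sufficiently large.

**Theorem 1 (the exact threshold).** Let $x$ have support $S$, independent uniformly distributed directions $x_i/|x_i|$, and arbitrary nonzero magnitudes.

(a) If $\psi(p)<\delta$ and $\mu\le c/\log N$, then $x$ is the unique solution of (BP) with probability at least $1-e^{-c/\mu}$.

(b) If $\psi(p)>\delta$, then $x$ is not a solution of (BP), with probability at least $1-e^{-cN}$.

Let $b_d=\mathbb E|\langle\sigma,e_1\rangle|$ for $\sigma$ uniform on the unit sphere of $\mathbb R^d$. Thus $b_1=1$ and $b_2=2/\pi$.

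**Theorem 2 (arbitrary signs).** Suppose $p<1/2$, $\psi(2p,b_d)<\delta$ and $\mu\le c/\log N$. With probability at least $1-e^{-c/\mu}$,
$$\|v_S\|_1\le(\tfrac12-c)\|v\|_1\qquad\text{for all }v\in\ker A.$$
On this event, for every $x$, every solution $\hat x$ of (BP) satisfies $\|\hat x-x\|_1\le c^{-1}\|x_{S^c}\|_1$.

**Proposition 3 (sharpness).** For every $p\in(0,1)$ there are real unit norm tight frames with $N=2M\to\infty$ and $\mu_F\le C_p/\log N$ for which recovery of the signal in Theorem 1 fails with probability tending to one.

At any fixed limiting aspect ratio, the theorems apply to all equiangular tight frames and all unions of mutually unbiased bases. For $N=2M$, the threshold is $k\approx0.386M$ in the real case and $k\approx0.458M$ in the complex case.

They also apply to $\lceil\delta N\rceil$ random rows of a unitary matrix with entries at most $B/\sqrt N$. Indeed, by Hoeffding's inequality, all entries of $P-\delta I$ are then $O(B^2\sqrt{\log N/N})$ with high probability.

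For real signals, Theorem 2 reaches half the Donoho–Tanner sparsity. In general, the choice $b\tau=\sqrt d+\sqrt{2\log(1/p)}$ gives $\psi(p,b)\le C_{d,b}\,p\log(e/p)$. So Theorem 2 holds for $p\le c_d\delta/\log(e/\delta)$. This answers both questions of Candès and Romberg in the negative. It also extends the linear sparsity guarantee of [12] to deterministic matrices and removes the dependence on $B$.

We do not treat the nonnegative and box-constrained programs also tested in [5], or the regime $\delta\to0$. The sparsity constant in Theorem 2 is not claimed to be sharp.

### 1.3 Method

Our use of random signs resembles the flipping idea of Mixon, Bajwa and Calderbank [1]. Changing the signs of frame vectors preserves the spectral norm and the worst-case coherence, but can make the row sums of the Gram matrix (the average coherence) small. Random signal signs amount to a random flipping: for a diagonal sign matrix $D$, recovering $Dx$ with $F$ is the same as recovering $x$ with $FD$.

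A row sum is the one-edge member of a family of Gram sums indexed by graphs. Averaging over flips removes every graph with a vertex of odd degree. We show that the remaining sums are asymptotically determined by the two flipping invariants, tightness and small coherence (§3).

This gives universality at each individual coordinate, from which we build a dual certificate with small error in the supremum norm (§§4–5). A contraction argument then gives exact recovery (§6).

Graph expansions are standard in [13, 14, 16]. The repeated truncation in §4 follows an idea of Lyubarskii and Vershynin [18]. Truncation with fresh random rows, followed by a comparison inequality, is used in [12].

## 2. Preliminaries

Throughout, $g$ is a standard Gaussian vector in $(\mathbb R^d)^N$. We use Gaussian concentration for Lipschitz functions, and Pisier's inequality [20]: for an integrable, locally Lipschitz function $H$ with values in a space of fixed dimension, and $q\ge2$,
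$$\|H(g)-\mathbb EH(g)\|_{L^q}\le C\sqrt q\,\big\|\,\|DH(g)\|\,\big\|_{L^q}.\tag{1}$$

Let $\xi_i=x_i/|x_i|$ on $S$ and $\xi_i=0$ elsewhere. Put
$$\mathcal K=\{v\in\ker A:\|v\|_1=1\},\qquad Z(\xi)=\max_{v\in\mathcal K}\big[\langle\xi,v\rangle-\|v_{S^c}\|_1\big].$$
The directional derivative of $\|\cdot\|_1$ at $x$ along $-v$ is $\|v_{S^c}\|_1-\langle\xi,v\rangle$. So $Z<0$ implies unique recovery. Also, $x$ fails to be a solution if and only if $Z>0$, or equivalently, if $V$ misses the subdifferential
$$\partial\|x\|_1=\{u:\ u_S=\xi_S,\ \|u\|_\infty\le1\}.$$

Setting blocks of $\xi$ to zero cannot increase $Z$. The hypotheses of both theorems are open conditions on $p$. Moreover, $P^2=P$ and flatness give $\mu\ge c/\sqrt N$, so errors $e^{-cN}$ can be absorbed in the stated probabilities. By coupling with a slightly larger or smaller density, it therefore suffices to use the **independent model**. In this model the $\xi_i$ are independent, zero with probability $1-p$, and otherwise uniform on the sphere.

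## 3. Universality at every coordinate

Call a function *tame* if it is $C^1$ and both it and its derivative have polynomial growth. The group $O(d)$ acts simultaneously on tuples of vectors in $\mathbb R^d$, and on tensors over $\mathbb R^d$. The words *invariant* and *equivariant* refer to this action.

Fix equivariant, Lipschitz, $C^1$ maps $f_t:(\mathbb R^d)^t\to\mathbb R^d$. Applying them blockwise, define
$$x^0=g,\qquad x^t=Pf_t(X^{t-1}),\qquad X^t_i=(x_i^0,\dots,x_i^t).\tag{2}$$

**Proposition 4.** For each $t$ and each tame invariant real function $h$, there is a number $\ell$ such that every $\delta$-flat sequence satisfies
$$\max_i|\mathbb Eh(X_i^t)-\ell|\to0.$$

### 3.1 Sums over graphs

Let $G$ be a connected multigraph with root $o$. Loops are allowed. Give each vertex $v$ a tensor $H_v\in(\mathbb R^d)^{\otimes\deg v}$, with one factor per half-edge. Orient the edges, and give each edge $e$ a $dN\times dN$ matrix $A^e$. Define
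$$G_i=\sum_{\phi:\,\phi(o)=i}\Big\langle\bigotimes_vH_v,\ \bigotimes_{e=(u,v)}A^e_{\phi(u)\phi(v)}\Big\rangle,\tag{3}$$
where $\phi$ labels the vertices by elements of $[N]$. Reversing an edge amounts to transposing its matrix.

**Lemma 5.** Suppose the $H_v$ are fixed invariant tensors, $P$ is $\delta$-flat, and $\|A^e-P\|\to0$ for each $e$. Then $G_i$ converges, uniformly in $i$, to a number depending only on $G$, $(H_v)$ and $\delta$.

*Proof.* Invariance under the flip $-I$ forces every tensor of odd order to vanish. So we may assume that all degrees are even. Then all edge cuts are even.

Uniformly in the indices, $A^e_{ij}=\delta\mathbf 1_{i=j}I+o(1)$. Also $\sum_j\|A^e_{ij}\|^2\le d\|A^e\|^2=O(1)$, and likewise for columns.

Call a multigraph $W$ *well connected* if every partition of its vertices into $s\ge2$ parts has at least $2s-1$ crossing edges. We claim that for such a graph and any vertex $w$,
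$$\max_i\sum_{\substack{\phi\text{ nonconstant}\\ \phi(w)=i}}\ \prod_{e=(u,v)}\|A^e_{\phi(u)\phi(v)}\|\to0.\tag{4}$$

A nonconstant labeling has an edge $e_0$ with distinct end labels, and that edge contributes $o(1)$. The Tutte–Nash-Williams theorem [22] says that a multigraph has two edge-disjoint spanning trees if every partition into $s$ parts has at least $2(s-1)$ crossing edges. So $W-e_0$ has two such trees.

Bound the factors from all remaining edges by $O(1)$, and apply Cauchy–Schwarz to the two tree products. For each tree, the sum of the squared product is $O(1)$, by summing out leaves one at a time. Summing over the choices of $e_0$ proves (4).

We now induct on the number of vertices. If $G$ has no two-edge cut, all cuts have at least four edges, so $G$ is well connected. By (4), only the constant labeling contributes to the limit, and its contribution converges as required.

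Otherwise, choose a minimal vertex set $W\not\ni o$ with exactly two boundary edges $e,e'$. Each nonempty proper subset of $W$ has at least four boundary edges in $G$. A partition of $W$ into $s\ge2$ parts therefore has at least $(4s-2)/2$ crossing edges. So the graph induced on $W$ is well connected.

Contract the tensors inside $W$ and sum over its labels, fixing the labels $j,l$ at the ends of $e,e'$ in $W$. These two ends may coincide. This gives a block matrix $B=(B_{jl})$.

By (4), the nonconstant labelings contribute a matrix whose row and column sums of block norms are $o(1)$. By the Schur test, its operator norm is $o(1)$. The constant labelings contribute a block diagonal matrix whose blocks converge uniformly to a fixed invariant $2$-tensor. Such a tensor equals $\kappa I$ for a scalar $\kappa$. Hence $\|B-\kappa I\|\to0$.

Orient $e$ into $W$ and $e'$ out of it. Replace $e,W,e'$ by one edge carrying
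$$A^eBA^{e'}=(\kappa-1)P+(P+E),\qquad\|E\|\to0,$$
where we used $P^2=P$. By linearity, the induction hypothesis applies. ∎

### 3.2 Trees with nonlinear weights

Fix $t$ and write $X=X^t$. A *diagram of level $t$* is a rooted tree $T$ with a tame equivariant function
$$h_v:(\mathbb R^d)^{t+1}\to(\mathbb R^d)^{\otimes\deg v}$$
at each vertex. Its value $T_i$ is given by (3), with $A^e=P$ and with $h_v(X_{\phi(v)})$ in place of $H_v$.

The map $g\mapsto X$ is odd and Lipschitz, with a constant independent of $N$ and $P$. By (1), there is $K$ such that $\|X_j\|_{L^s}\le K\sqrt s$ for all $j$ and all $s\ge2$. Define
$$[h]_q=\sup_Y\big(\|h(Y)\|_{L^q}+\|Dh(Y)\|_{L^q}\big),$$
where $Y$ ranges over all random vectors satisfying these moment bounds.

**Lemma 6.** There are $C,q$, independent of $N$, $P$ and the weights, such that $\max_i|\mathbb ET_i|\le C\prod_v[h_v]_q$.

*Proof.* Expand the tensor contraction in coordinates. This gives a bounded number of terms. In each, every edge carries a scalar $N\times N$ matrix $A^e$ of norm at most one, and every weight is scalar with
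$$h_v(-y)=(-1)^{\deg v}h_v(y).$$
For a set $U\ni o$ of *pinned* vertices and $\lambda\in[N]^U$, put
$$F_U(\lambda)=\sum_{\phi|_U=\lambda}\ \prod_{e=(u,v)}A^e_{\phi(u)\phi(v)}\prod_{v\notin U}h_v(X_{\phi(v)}).$$
We prove that for each $q\ge2$ there are $C,q'$ with
$$\max_i\sum_{\lambda:\,\lambda(o)=i}\|F_U(\lambda)\|_{L^q}^2\le C\prod_{v\notin U}[h_v]_{q'}^2.\tag{5}$$
The lemma follows from the case $U=\{o\}$ by Cauchy–Schwarz.

Induct first on the number of edges and then on the number of unpinned vertices. The claim is clear for a single vertex, and for a single edge with both ends pinned.

Suppose a pinned vertex $v$ has degree at least two. Split $T$ at $v$ into two smaller trees, one rooted at $o$ and the other at $v$. Then $F_U$ factors. Apply Hölder's inequality, and then the induction hypothesis to the second tree and to the first, in that order.

It remains to treat the case where all pinned vertices are leaves and some vertex is unpinned. We bound the mean and the fluctuation of $F_U$ separately.

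*The mean.* If $U=\{o\}$, then $\sum_{v\ne o}\deg v$ is odd. So $F_U$ is odd in $g$ and has mean zero.

Otherwise, take a pinned leaf $w\ne o$. Its neighbor $v$ is unpinned. Let $F'$ correspond to the tree $T-w$ with $v$ also pinned. Since the matrix on the edge $vw$ has norm at most one,
$$\sum_lF_U(\lambda',l)^2\le\sum_jF'(\lambda',j)^2\,h_v(X_j)^2.$$
Here $l$ labels $w$, $j$ labels $v$, and $\lambda'$ labels $U\setminus\{w\}$. Take expectations, and use Hölder's inequality and the induction hypothesis. This bounds $\sum_\lambda(\mathbb EF_U(\lambda))^2$ by the right side of (5).

*The fluctuation.* Since $g\mapsto X$ is Lipschitz, the chain rule gives
$$\|\nabla F_U(\lambda)\|_2^2\le C\sum_{v\notin U}\sum_jF_{U\cup\{v\}}(\lambda,j)^2\,|Dh_v(X_j)|^2.$$
By (1), Minkowski's inequality in $L^{q/2}$, and Hölder's inequality,
$$\|F_U(\lambda)-\mathbb EF_U(\lambda)\|_{L^q}^2\le C\sum_{v\notin U}[h_v]_{2q}^2\sum_j\|F_{U\cup\{v\}}(\lambda,j)\|_{L^{2q}}^2.$$
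Sum over $\lambda$ and use the inner induction. ∎

### 3.3 Proof of Proposition 4

We first check that every tame equivariant $h$ can be approximated in $[\cdot]_q$ by equivariant polynomials.

By the uniform tail bounds on $Y$, we may cut $h$ off smoothly outside a large ball, and then extend it periodically with a much larger period. Fejér means approximate the result uniformly in $C^1$ by trigonometric polynomials. The Taylor polynomials of each $e^{\mathrm i\langle\omega,y\rangle}$ converge in $[\cdot]_q$, because
$$\frac{(|\omega|K\sqrt{nq})^n}{n!}\to0\qquad(n\to\infty).$$
Finally, averaging over $O(d)$ makes the approximation equivariant without increasing the error.

We now prove, by induction on $t$, that for every diagram $\mathbb ET_i$ converges uniformly in $i$ to a limit independent of the flat sequence. The proposition is the case of a single vertex.

For $t=0$, the $X_j=g_j$ are independent. Group the labelings by their partition $\pi$ into level sets. Taking expectations assigns to each block $B$ of $\pi$ the invariant tensor $\mathbb E\bigotimes_{v\in B}h_v(g_1)$.

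By Möbius inversion, the sum over labelings with partition exactly $\pi$ is a fixed linear combination of sums over labelings that are constant on the blocks of coarser partitions. Each such sum has the form (3) for a quotient of $T$, with invariant tensors. Lemma 5 applies.

For $t\ge1$, multilinearity and Lemma 6 let us replace the weights by equivariant polynomials, with an arbitrarily small error that is uniform in $N,P,i$. Decompose each polynomial by its degree in the last argument:
$$h_v(X^t_j)=\sum_nh_{v,n}(X_j^{t-1})\big[(x_j^t)^{\otimes n}\big].$$
When chosen symmetric in their last $n$ factors, the coefficients $h_{v,n}$ are unique, hence equivariant.

Substituting $x_j^t=\sum_lP_{jl}f_t(X_l^{t-1})$ attaches to $v$ exactly $n$ new leaves, each with weight $f_t$. We obtain a fixed finite sum of diagrams of level $t-1$, which completes the induction. ∎

## 4. From small moments to small supremum norm

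**Lemma 7.** There are $a_0,C>0$, depending only on $d,\delta$, with the following property. Suppose $N\ge8$, $P_{ii}\succeq\frac\delta2I$ for all $i$, and $0<\mu\log N\le1$. Let $r=r(g)\in(\mathbb R^d)^N$ be $1$-Lipschitz for the Euclidean norms, with $\max_i\|r_i\|_{L^4}\le a\le a_0$. Then
$$\mathbb E\operatorname{dist}_\infty(r,V)\le Ca^{1/4}+C(\mu\log N)^{1/3}.$$

*Proof.* Let $\Delta$ be the block diagonal part of $P$, and let $Q=P-\Delta$. Then $\sum_j\|Q_{ij}\|^2\le d$. For $0<\tau\le1$, set
$$y_j=(|r_j|-\tau)_+\frac{r_j}{|r_j|},\qquad\tilde y=y-\mathbb Ey.$$
The map $y$ is $1$-Lipschitz, $\|r-y\|_\infty\le\tau$, and $|\mathbb Ey_j|\le\min(a,a^2/\tau)$.

We claim that for each deterministic block diagonal $B$ with $\|B\|\le2/\delta$, and each $q\ge2$,
$$\|(QB\tilde y)_i\|_{L^q}\le C\Big(\frac{\sqrt q\,a^2}{\tau^2}+\frac{q\mu}\tau\Big).\tag{6}$$
Almost everywhere, $Dy_j=0$ on $\{|r_j|\le\tau\}$. By Cauchy–Schwarz, the derivative of $(QB\tilde y)_i$ has norm at most
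$$\|B\|\Big(\sum_j\|Q_{ij}\|^2\mathbf 1_{|r_j|>\tau}\Big)^{1/2}\le\frac{2\|B\|}\tau Y_i,$$
where
$$Y_i^2=\sum_j\|Q_{ij}\|^2(|r_j|-\tau/2)_+^2.$$
The function $Y_i$ is $\mu$-Lipschitz. Since $(s-\tau/2)_+\le2s^2/\tau$, we have $\mathbb EY_i\le Ca^2/\tau$. So (1) gives $\|Y_i\|_{L^q}\le C(a^2/\tau+\mu\sqrt q)$. A second application of (1) proves (6).

*Reducing $a$.* Suppose $a^2>\mu$. Take $\tau=a^{1/4}$ and $r'=(I-P)\tilde y$. Then $r'$ is again $1$-Lipschitz, and
$$\operatorname{dist}_\infty(r,V)\le\operatorname{dist}_\infty(r',V)+2a^{1/4}.$$
Since $r'_i=(I-P_{ii})\tilde y_i-(Q\tilde y)_i$, inequality (6) with $q=4$ gives
$$\|r'_i\|_{L^4}\le(1-\delta/2)a+Ca^{3/2}\le(1-\delta/4)a,$$
provided $a_0$ is small. Repeat this step, each time replacing $a$ by $(1-\delta/4)a$, until $a^2\le\mu$. The costs form a geometric series, with sum at most $C$ times the initial value of $a^{1/4}$.

*The last step.* Now suppose $a^2\le\mu$. Take $q=\log N$ and $\tau=(q\mu)^{1/3}$. Since $\tilde y+Q\Delta^{-1}\tilde y=P\Delta^{-1}\tilde y\in V$,
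$$\operatorname{dist}_\infty(r,V)\le\tau+a+\|Q\Delta^{-1}\tilde y\|_\infty.$$
By (6), the last term has expectation at most $CN^{1/q}q\mu/\tau^2\le C'\tau$. Also $a\le\tau$. ∎

## 5. Approximate dual certificates

Fix $b\in(0,1]$ and a smooth function $\theta:[0,\infty)\to[0,1]$ that is zero near $0$ and one near infinity. For $y\in\mathbb R^d$, put
$$m(y)=\theta(|y|)\frac y{|y|},\qquad\rho(y)=b\big(1-\theta(|y|)\big).$$
These maps are smooth and Lipschitz. The random set
$$\mathcal C=\{z:\ |z_i-m(g_i)|\le\rho(g_i)\text{ for all }i\}$$
is a smoothed version of the subdifferential. All its points satisfy $\|z\|_\infty\le1$. With $\gamma$ independent of $g_1$, define
$$\Lambda(\tau)=\Big(\mathbb E\big(|\gamma-\tau m(g_1)|-\tau\rho(g_1)\big)_+^2\Big)^{1/2},\qquad\Psi=\frac1d\min_{\tau\ge0}\Lambda(\tau)^2.$$

**Lemma 8.** There is a deterministic $\delta$-flat sequence $V^\circ$ with the following properties.

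* If $\Psi<\delta$, then $\mathbb P(V^\circ\cap\mathcal C\ne\emptyset)\to1$.
* If $\Psi>\delta$, then $\mathbb P(\operatorname{dist}_2(V^\circ,\mathcal C)>\eta\sqrt N)\to1$ for some $\eta>0$.

*Proof.* We use the following case of [3, Theorem I]. Let $K\subset\mathbb R^n$ be a closed convex cone, and let $\Gamma$ be standard Gaussian in $\mathbb R^n$. A uniformly random subspace of dimension at least $\mathbb E\operatorname{dist}_2(\Gamma,K)^2+s\sqrt n$ meets $K\setminus\{0\}$ with probability at least $1-4e^{-s^2/8}$. If its dimension is at most $\mathbb E\operatorname{dist}_2(\Gamma,K)^2-s\sqrt n$, this probability is at most $4e^{-s^2/8}$.

Let $p_0=\mathbb P(\theta(|g_1|)=1)>0$. With probability tending to one, at least $p_0N/2$ factors of $\mathcal C$ are single unit vectors. Work on this event. For $0\le\eta\le\sqrt{p_0/8}$, every point of
$$\mathcal C_\eta=\{z:\operatorname{dist}_2(z,\mathcal C)\le\eta\sqrt N\}$$
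has norm at least $\sqrt{p_0N/8}$. So the cone $K_\eta$ generated by $\mathcal C_\eta$ is closed and convex, and
$$\operatorname{dist}_2(\Gamma,K_\eta)=\inf_{\tau\ge0}\big(\operatorname{dist}_2(\Gamma,\tau\mathcal C)-\tau\eta\sqrt N\big)_+.$$
The point of $K_\eta$ nearest to $\Gamma$ has norm at most $\|\Gamma\|_2$. With probability tending to one, we may therefore restrict $\tau$ to a fixed interval $[0,\tau_0]$, independent of $\eta$. Enlarge this interval to contain a minimizer of $\Lambda$.

The function $\tau\mapsto N^{-1/2}\operatorname{dist}_2(\Gamma,\tau\mathcal C)$ is $1$-Lipschitz. By the law of large numbers, it converges in probability to $\Lambda$, uniformly on $[0,\tau_0]$. The bound $\operatorname{dist}_2(\Gamma,K_\eta)\le\|\Gamma\|_2$ gives uniform integrability. Hence, in probability,
$$\frac{\mathbb E_\Gamma\operatorname{dist}_2(\Gamma,K_\eta)^2}{dN}\to\frac1d\min_{0\le\tau\le\tau_0}(\Lambda(\tau)-\tau\eta)_+^2.$$
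The limit is continuous in $\eta$ and equals $\Psi$ at $\eta=0$.

The cited theorem now gives both assertions for a uniformly random subspace of dimension $\lfloor\delta dN\rfloor$. By concentration on the sphere and a union bound, its projection differs entrywise from $\delta I$ by $O(\sqrt{\log N/N})$, with probability tending to one. Markov's inequality lets us fix a deterministic sequence with all the required properties. ∎

**Proposition 9.** Let $V$ run through any $\delta$-flat sequence.

(a) If $\Psi<\delta$ and $\mu\log N\le1$, then $\mathbb E\operatorname{dist}_\infty(\mathcal C,V)\le C(\mu\log N)^{1/3}+o(1)$.

(b) If $\Psi>\delta$, then $\mathbb P(V\cap\mathcal C\ne\emptyset)\le e^{-cN}$ for large $N$.

The constants depend only on $d,\delta,\theta,b$.

*Proof.* We run a smoothed alternating projection. Fix $\varepsilon>0$ and an integer $J\ge1$. Choose a smooth $\chi$ that vanishes on $(-\infty,\varepsilon/2]$, with $0\le\chi'\le1$ and $\chi'=1$ on $[\varepsilon,\infty)$. Then $s-\varepsilon\le\chi(s)\le s_+$. Define
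$$R(y,u)=\chi\big(|u-m(y)|-\rho(y)\big)\,\nu,\qquad\nu=\frac{u-m(y)}{|u-m(y)|},$$
with $R=0$ when $u=m(y)$. This map is smooth and equivariant. It has three properties.

1. The point $u-R(y,u)$ is within $\varepsilon$ of the ball with center $m(y)$ and radius $\rho(y)$.
2. For every $w$ in that ball, $\langle R,u-w\rangle\ge|R|^2$.
3. Its directional derivatives have the form $\dot R=D(\dot u-\zeta)$, with $0\preceq D\preceq I$ and $|\zeta|\le L|\dot y|$. Here $L=\operatorname{Lip}m+\operatorname{Lip}\rho$.

The first two follow from the bounds on $\chi$. For the third, differentiation gives
$$D=\chi'\,\nu\nu^{\mathsf T}+\frac{\chi}{|u-m|}(I-\nu\nu^{\mathsf T}),\qquad\zeta=\dot m+\nu\dot\rho.$$

Now set
$$u^0=0,\qquad r^t=R(g,u^t),\qquad u^{t+1}=P(u^t-r^t),\qquad\bar r=\frac1J\sum_{t<J}r^t.$$
This is an iteration of the form (2). Each $u^t$ lies in $V$. By property 1 and convexity, the average of the vectors $u^t-r^t$ is within $\varepsilon$ of $\mathcal C$ in $\|\cdot\|_\infty$. Therefore
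$$\operatorname{dist}_\infty(\mathcal C,V)\le\varepsilon+\operatorname{dist}_\infty(\bar r,V),\qquad\operatorname{dist}_2(\mathcal C,V)\le\varepsilon\sqrt N+\|\bar r\|_2.\tag{7}$$

If $w\in V\cap\mathcal C$, property 2 gives $\|u^{t+1}-w\|_2^2\le\|u^t-w\|_2^2-\|r^t\|_2^2$. Summing over $t$, we obtain
$$V\cap\mathcal C\ne\emptyset\quad\Longrightarrow\quad\|\bar r\|_2^2\le N/J.\tag{8}$$

Next, differentiate with respect to $g$ in a unit direction. Property 3 gives $\langle\dot r^t,\dot u^t\rangle\ge\|\dot r^t\|_2^2-L\|\dot r^t\|_2$. Hence
$$\|\dot u^{t+1}\|_2^2\le\|\dot u^t-\dot r^t\|_2^2\le\|\dot u^t\|_2^2-\tfrac12\|\dot r^t\|_2^2+2L^2.$$
It follows that $\sum_{t<J}\|\dot r^t\|_2^2\le4L^2J$. Thus **$\bar r$ is $2L$-Lipschitz, uniformly in $J$ and $\varepsilon$.** Since $\bar r$ is odd in $g$, (1) also gives $\|\bar r_i\|_{L^6}\le CL$.

By Proposition 4, $\mathbb E|\bar r_i|^2\to\ell$ uniformly in $i$, with the same $\ell=\ell(J,\varepsilon)$ for $V$ and for $V^\circ$. By Gaussian concentration, $\|\bar r\|_2/\sqrt N\to\sqrt\ell$ in probability and in mean, for both sequences.

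(a) Apply (8) and Lemma 8 to $V^\circ$. This gives $\ell\le1/J$. For $V$ and large $N$, it follows that
$$\mathbb E|\bar r_i|^4\le\|\bar r_i\|_{L^2}\|\bar r_i\|_{L^6}^3\le CJ^{-1/2}\qquad\text{for every }i.$$
For large $J$, Lemma 7 applies to $\bar r/(2L)$. With (7), it gives
$$\mathbb E\operatorname{dist}_\infty(\mathcal C,V)\le\varepsilon+CJ^{-1/32}+C(\mu\log N)^{1/3}$$
for large $N$. Since $C$ does not depend on $J$ or $\varepsilon$, this proves (a).

(b) Take $\varepsilon=\eta/2$ and $J\ge16/\eta^2$. Applying (7) and Lemma 8 to $V^\circ$ gives $\sqrt\ell\ge\eta/2$. By (8), the event $V\cap\mathcal C\ne\emptyset$ forces $\|\bar r\|_2\le\eta\sqrt N/4$. By Gaussian concentration, this has probability at most $e^{-cN}$. ∎

## 6. Proofs of the main results

To realize the independent model with density $p'$, choose $s$ with $\mathbb P(|g_1|\ge s)=p'$, and put
$$\xi_i'=\mathbf 1_{|g_i|\ge s}\,\frac{g_i}{|g_i|},\qquad S'=\operatorname{supp}\xi'.$$
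Suppose $\theta$ differs from $\mathbf 1_{[s,\infty)}$ only on an interval shrinking to $s$. Then $\Psi\to\psi(p',b)$. Indeed, $\Lambda^2$ converges locally uniformly to the expression defining $\psi$, and the bound $\Lambda(\tau)^2\ge p_0\tau^2$ keeps the minimizers bounded.

### Proof of Theorem 1(b)

Take $p'=p$ and $b=1$. Choose $\theta$ vanishing on $[0,s]$, with $\Psi>\delta$. Then $\partial\|x\|_1\subset\mathcal C$, so Proposition 9(b) applies. ∎

### Three inequalities

Suppose $\psi(p',b)<\delta$ and $\mu\log N\le1$. Choose $\theta$ equal to one on $[s,\infty)$, with $\Psi<\delta$. Let
$$\omega=C(\mu\log N)^{1/3}+o(1)$$
be the bound in Proposition 9(a).

**Averaging the certificate.** For $v\in\mathcal K$, $z\in\mathcal C$ and $u\in V$,
$$\sum_i\big(\langle m(g_i),v_i\rangle-\rho(g_i)|v_i|\big)\le\langle z,v\rangle=\langle z-u,v\rangle\le\|z-u\|_\infty.$$
We have $\mathbb E[m(g_i)\mid\xi']=\xi'_i$ and $\mathbb E[\rho(g_i)\mid\xi']\le b\mathbf 1_{i\notin S'}$. Jensen's inequality therefore gives
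$$\mathbb E\max_{v\in\mathcal K}\big[\langle\xi',v\rangle-b\|v_{(S')^c}\|_1\big]\le\omega.\tag{9}$$

**Contraction.** Let $a_i\in[-1,1]$ be independent mean-zero variables, independent of $S'$. Then
$$\mathbb E\max_{v\in\mathcal K}\Big[b_d\sum_{i\in S'}a_i|v_i|-b\|v_{(S')^c}\|_1\Big]\le\omega.\tag{10}$$
This follows from Maurer's vector contraction argument [19], which we recall. Each $a_i$ is the conditional mean of a uniform random sign. By Jensen's inequality, it suffices to treat uniform signs.

For any bounded function $\Phi$ on $\mathcal K$, and $\sigma$ uniform on the sphere,
$$\begin{aligned}2\,\mathbb E\sup_v\big[b_da_i|v_i|+\Phi(v)\big]&=\sup_{v,w}\big[b_d(|v_i|-|w_i|)+\Phi(v)+\Phi(w)\big]\\&\le\mathbb E\sup_{v,w}\big[|\langle\sigma,v_i-w_i\rangle|+\Phi(v)+\Phi(w)\big]\\&=2\,\mathbb E\sup_v\big[\langle\sigma,v_i\rangle+\Phi(v)\big].\end{aligned}$$
In the last step, the absolute value is removed by exchanging $v$ and $w$. Condition on $S'$, apply this to one coordinate at a time, and use (9). This proves (10).

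**Concentration.** Let $Y=\max_{v\in\mathcal K}\sum_i\varphi(\xi_i,v_i)$, where the $\xi_i$ are independent and $|\varphi(\xi_i,v_i)|\le|v_i|$. For large $N$ and all $t>0$,
$$\mathbb P(Y>\mathbb EY+t)\le\exp\Big(-\frac{\delta t^2}{16\mu}\Big).\tag{11}$$
Indeed, each $v\in\mathcal K$ satisfies $P_{ii}v_i=-\sum_{j\ne i}P_{ij}v_j$. Hence $\|v\|_2^2\le\|v\|_\infty\le2\mu/\delta$.

Let $Y_i$ be the infimum of $Y$ over the value of $\xi_i$. Evaluating at a maximizer $v$ gives
$$\sum_i(Y-Y_i)^2\le4\|v\|_2^2\le8\mu/\delta.$$
By [21, Theorem 6.7], an almost sure bound $\sum_i(Y-Y_i)^2\le w$ implies $\mathbb P(Y>\mathbb EY+t)\le e^{-t^2/(2w)}$. This proves (11).

In the next two proofs we take $p'>p$ and put $\kappa=p/p'$. Let $\beta_i$ be independent Bernoulli variables of mean $\kappa$, independent of $g$. Then $\xi_i=\beta_i\xi_i'$ follows the independent model with density $p$. Its support is $S$.

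### Proof of Theorem 1(a)

Choose $p'\in(p,1)$ with $\psi(p')<\delta$, and take $b=1$. Put $\alpha=(1-p')/(1-p)<1$. We have
$$\mathbb E[\xi'\mid\xi]=\xi,\qquad\mathbb P(i\notin S'\mid\xi)=\alpha\mathbf 1_{i\notin S}.$$
So (9) and Jensen's inequality give
$$\mathbb E\max_{v\in\mathcal K}\big[\langle\xi,v\rangle-\alpha\|v_{S^c}\|_1\big]\le\omega.\tag{12}$$

Next, use (10) with $a_i=\beta_i-\kappa$. For $v\in\mathcal K$,
$$\sum_{i\in S'}a_i|v_i|=\|v_S\|_1-\kappa\|v_{S'}\|_1\ge1-\kappa-\|v_{S^c}\|_1.$$
Since $b_d\le1$ and $(S')^c\subset S^c$, we obtain
$$\mathbb E\max_{v\in\mathcal K}\big[-2\|v_{S^c}\|_1\big]\le\omega-b_d(1-\kappa).\tag{13}$$

Adding $(1-\alpha)/2$ times (13) to (12) yields
$$\mathbb EZ(\xi)\le2\omega-\tfrac12b_d(1-\alpha)(1-\kappa).$$
If $\mu\le c/\log N$ with $c$ small, and $N$ is large, the right side is below a fixed negative constant. By (11), after decreasing $c$, we have $Z<0$ with probability at least $1-e^{-c/\mu}$. ∎

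### Proof of Theorem 2

Choose $p'\in(2p,1)$ with $\psi(p',b_d)<\delta$, and take $b=b_d$. Since $\kappa<1/2$, we may use $a_i=(\beta_i-\kappa)/(1-\kappa)$ in (10). This gives
$$\mathbb E\max_{v\in\mathcal K}\Big[\|v_S\|_1-\frac p{p'-p}\|v_{S'\setminus S}\|_1-\|v_{(S')^c}\|_1\Big]\le\frac\omega{b_d}.$$
Given $S$, each $i\notin S$ belongs to $S'$ with probability $(p'-p)/(1-p)$. Its average coefficient is therefore $-\alpha'$, where
$$\alpha'=\frac{1+p-p'}{1-p}<1.$$
By Jensen's inequality and $\|v_{S^c}\|_1=1-\|v_S\|_1$,
$$\mathbb E\max_{v\in\mathcal K}\|v_S\|_1\le\frac{\alpha'+\omega/b_d}{1+\alpha'}.$$
For small $\omega$, this is less than $1/2$ by a fixed amount. Now (11) proves the first assertion.

For the second, put $v=\hat x-x\in\ker A$. The inequality $\|\hat x\|_1\le\|x\|_1$ gives
$$2c\|v\|_1\le\|v_{S^c}\|_1-\|v_S\|_1\le2\|x_{S^c}\|_1.\qquad∎$$

### Proof of Proposition 3

Let $s=2^r$, and let $H$ be the normalized Walsh–Hadamard matrix indexed by $\mathbb F_2^{2r}$. For an $r$-dimensional subspace $W$, we have $H\mathbf 1_W=\mathbf 1_{W^\perp}$. So $[I\ H]$ has a null vector $w$ with exactly $2s$ nonzero entries, all equal to $\pm1$.

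Let $F$ be the direct sum of $\lceil(4/p)^{3s}\rceil$ copies of $[I\ H]$. It is a unit norm tight frame with $N=2M$ and $\mu_F=1/s\le C_p/\log N$.

In the independent model with density $p/2$, each copy has $\xi=w$ on $\operatorname{supp}w$ with probability $(p/4)^{2s}$, independently of the others. With probability tending to one, this happens in some copy, and then $Z(\xi)>0$. The monotonicity in §2 transfers the failure to uniform supports with $k/N\to p$. ∎
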